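\documentclass[12pt]{amsart}
\usepackage{amsthm,amssymb}

\swapnumbers
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{noTitle}[Theorem]{}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fz}{\mathfrak z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\partial\bar\partial}

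\begin{document}

\title{Lipschitz convexity for moment maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The convexity theorems of Atiyah, Guillemin--Sternberg and Kirwan
\cite{A,GS,Ki} say that the image of a moment map meets a Weyl chamber
in a convex set and that its level sets are connected.
Bjorndahl and Karshon \cite{BK} showed how statements of this kind
follow from a single property: any two points are joined by a path
that maps monotonically onto a straight segment.
Their argument controls the length of the image of the path.
It gives no bound on the length of the path itself.

Here we prove that these paths can be taken to be short, and that
for linear actions the bounds are absolute constants.
Let a compact connected group $K$ act unitarily on a vector space $V$.
We show that every symplectic quotient of $V$ is a convex subset of the
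orbit space $V/K$ up to a factor of less than two:
\begin{equation}\label{intro}
 \text{distance within the symplectic quotient}
 \ \le\ 1.9\cdot\text{distance in } V/K .
\end{equation}
This holds for every group, every representation and every central
value of the moment map, singular or not.
With another absolute constant, the same is true for paths that lie
over straight segments.
See Theorems \ref{level} and \ref{straight}.
A ``local to global'' principle then gives a Lipschitz form of the
convexity theorem on every compact Hamiltonian manifold; see
Theorems \ref{localglobal} and \ref{manifold}.

The proof joins two vectors by a \emph{complex} line and moves each
point of the line to the desired level by the complexified group.
The lengths of the resulting paths are governed by one subharmonic
function of one complex variable, so the dimension never enters.
The method also works in infinite dimensions. In section
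\ref{sec:examples} we prove \eqref{intro} for the Atiyah--Bott metric
on the moduli space of stable bundles, in every rank and on every
closed Riemann surface.
Section \ref{sec:earlier} describes related work and the sources of
the ideas that we use.

\section{Short arcs for subharmonic functions}

We write $\dd=\partial^2/\partial z\,\partial\bar z$, which is a quarter
of the Laplacian, and $dA$ for the area measure on $\C$. Let
$$ h(z)=|z(1-z)|^{-3/2}. $$
The classical complex beta integral
$$ \int_\C |z|^{2a-2}|1-z|^{2b-2}\,dA
 =\pi\,\frac{\Gamma(a)\Gamma(b)\Gamma(1-a-b)}
            {\Gamma(1-a)\Gamma(1-b)\Gamma(a+b)}, $$
with $a=b=\frac14$, gives
\begin{equation}\label{alpha}
 \alpha:=\int_\C h\,dA=\pi\,\frac{\Gamma(1/4)^2}{\Gamma(3/4)^2}<27.51 .
\end{equation}

\begin{Lemma}[Weighted area]\label{area}
Let $\delta>0$, and let $I\colon\C\to[0,\infty]$ be such that
$\delta^2|z|^2-I(z)$ is subharmonic.
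\begin{enumerate}
\item If $I(a)=0$, then
$\int_{|z-a|\le r}I\,dA\le\frac{\pi}{2}\delta^2r^4$ for all $r>0$.
\item If $I(0)=I(1)=0$, then the positive measure
$\nu=\dd(\delta^2|z|^2-I)$ satisfies
$$ \int_{\C\smallsetminus\{0,1\}}h\,d\nu\le\alpha\delta^2 . $$
\end{enumerate}
\end{Lemma}

\begin{proof}
The function $\delta^2|z-a|^2-I(z)$ is subharmonic and vanishes at $a$.
So its integral over a disc centered at $a$ is nonnegative.
This proves~(1).

For small $r$, take a smooth function $0\le\chi\le1$ that vanishes
within distance $r$ of $\{0,1\}$ and for $|z|\ge2/r$, and that equals $1$
at the points with $|z|\le1/r$ whose distance from $\{0,1\}$ is at least
$2r$. On each of the three transition annuli let $\chi$ be a rescaling
of a fixed profile. Then
$$ \int\chi h\,d\nu=\delta^2\int\chi h\,dA-\int I\,\dd(\chi h)\,dA . $$
Since $\log h$ is harmonic, $\dd h\ge0$. So the region where $\chi=1$
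makes a nonnegative contribution to the last integral.
On the two small annuli $\dd(\chi h)=O(r^{-7/2})$, and on the large
annulus $\dd(\chi h)=O(r^5)$. By (1), these annuli contribute
$O(r^{1/2})$ and $O(r)$. Letting $r\to0$ and applying Fatou's lemma,
we obtain~(2).
\end{proof}

\begin{Lemma}[A random arc]\label{arc}
There are a constant $\beta>7.68$ and a random path
$c\colon[0,1]\to\C$ from $0$ to $1$, smooth and regular on $(0,1)$,
such that
$$ \EE\int_0^1\sigma(c(s))^2\,|c'(s)|^2\,ds
   =\frac1\beta\int_\C h\,\sigma^2\,dA $$
for every Borel function $\sigma\ge0$.
Any given point other than $0$ and $1$ is almost surely missed by $c$.
\end{Lemma}

\begin{proof}
The map $r+i\theta\mapsto z_\theta(r)=1/(1+e^{-r-i\theta})$ takes the
strip $|\theta|<\pi$ conformally onto the complement of
$(-\infty,0]\cup[1,\infty)$.
Each curve $z_\theta$ is a circular arc or a segment from $0$ to $1$. Let
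$$ R(\theta)=\int_\R\frac{dr}{h(z_\theta(r))},\qquad
   \beta=\int_{-\pi}^{\pi}\frac{d\theta}{R(\theta)} . $$
Choose $\theta$ with probability density $1/(\beta R(\theta))$, and let
$c$ be the arc $z_\theta$ with the parameter $s$ given by
$ds=dr/(R(\theta)h)$. The expectation in the lemma is then
$$ \frac1\beta\iint h\,\sigma^2\,|z_\theta'(r)|^2\,dr\,d\theta
  =\frac1\beta\int_\C h\,\sigma^2\,dA . $$

It remains to estimate $\beta$. Put $p=\sinh(r/2)$ and
$q=\cos(\theta/2)$. Then $|z(1-z)|^{-1}=4(p^2+q^2)$ at $z=z_\theta(r)$.
By the Cauchy--Schwarz inequality,
\begin{align*}
 4R(\theta)&=\int_\R\frac{dp}{(p^2+q^2)^{3/2}(1+p^2)^{1/2}}\\
 &\le\left(\int_\R\frac{dp}{(p^2+q^2)^2}\right)^{1/2}
     \left(\int_\R\frac{dp}{(p^2+q^2)(1+p^2)}\right)^{1/2}
  =\frac{\pi}{q^2\sqrt{2(1+q)}} .
\end{align*}
Since $\sqrt{2(1+q)}=2\cos(\theta/4)$,
$$ \beta\ge\frac8\pi\int_{-\pi}^{\pi}
   \cos^2\frac\theta2\,\cos\frac\theta4\,d\theta
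   =\frac{256\sqrt2}{15\pi}>7.68 . $$
\end{proof}

The constant in \eqref{intro} comes from
\begin{equation}\label{ratio}
 \alpha/\beta<3.59<1.9^2 .
\end{equation}

\section{Lipschitz convexity of maps}

Following \cite{BK}, we call a path in $\R^n$ \emph{monotone straight}
if it is constant or is a weakly monotone parametrization of a segment.

\begin{Definition}
Let $(X,d)$ be a metric space and $\Psi\colon X\to\R^n$ a continuous map.
A path $\gamma$ in $X$ from $x_0$ to $x_1$ is \emph{$L$-straight} if
$\Psi\circ\gamma$ is monotone straight and the length of $\gamma$ is at
most $L\,d(x_0,x_1)$.
The map $\Psi$ is \emph{Lipschitz convex} if, for some $L$, every two
points of $X$ are joined by an $L$-straight path.
\end{Definition}

A Lipschitz convex map is convex in the sense of \cite{BK}. Moreover, on
each of its level sets the intrinsic distance is at most $L$ times the
ambient distance, with the same $L$ for all levels.

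\begin{noTitle}\label{notation}
Let $K$ be a compact connected Lie group that acts unitarily on a finite
dimensional Hermitian space $V$. The orbit space $V/K$ has the metric
$$ d(Ku,Kv)=\min_{k\in K}\|u-kv\| . $$
The elements of $\fp=i\fk$ act by Hermitian operators. We identify
$\fk^*$ with $\fp^*$ and normalize the moment map as
$$ \Phi\colon V\to\fp^*,\qquad\Phi(v)(\xi)=\langle\xi v,v\rangle . $$
Fix an invariant inner product on $\fp$, a maximal abelian subspace
$\fa\subset\fp$, and a closed Weyl chamber
$\fa_+^*\subset\fa^*\subset\fp^*$. Let
$$ \Psi\colon V/K\to\fa^*_+ $$
send $Kv$ to the point where the orbit of $\Phi(v)$ meets $\fa_+^*$.
We call the sets $k\cdot\fa_+^*$, for $k\in K$, \emph{chambers}.
A value $\lambda$ is \emph{central} if it is fixed by $K$.
A central value lies in every chamber, and its level set
$\Psi^{-1}(\lambda)$ is the symplectic quotient $\Phi^{-1}(\lambda)/K$.
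\end{noTitle}

Our main results are the next two theorems. They are proved in
section~\ref{sec:proofs}.

\begin{Theorem}[Level sets are nearly convex]\label{level}
Suppose that $\Phi(u)=\Phi(v)$. Then $Ku$ and $Kv$ are joined, within a
level set of $\Psi$, by a path of length at most $1.9\,\|u-v\|$.

In particular, for every central $\lambda$, the intrinsic distance
$d_\lambda$ of the symplectic quotient $\Phi^{-1}(\lambda)/K$ satisfies
$$ d\le d_\lambda\le1.9\,d . $$
\end{Theorem}

\begin{Theorem}[Segments have short lifts]\label{straight}
There is an absolute constant $C$, independent of $K$ and $V$, with the
following property. Suppose that $\Phi(u)$ and $\Phi(v)$ lie in a common
chamber, and let $\lambda_t=(1-t)\Psi(Ku)+t\Psi(Kv)$.
\begin{enumerate}
\item[(a)] There is a path $\gamma\colon[0,1]\to V/K$ from $Ku$ to $Kv$,
of length at most $C\|u-v\|$, such that $\Psi(\gamma(t))=\lambda_t$ for
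all $t$.
\item[(b)] For every $t\in(0,1]$ there is $w\in V$ with
$\Psi(Kw)=\lambda_t$ and
$$ \|w-u\|\le C\sqrt{t\log(e/t)}\;\|u-v\| . $$
\end{enumerate}
\end{Theorem}

\begin{Example}
Let $U(1)$ act on $\C^2$ by scalars. The orbits of two orthogonal unit
vectors are at distance $\sqrt2$ in $\C^2/U(1)$ and at distance $\pi/2$
in the symplectic quotient $\C\PP^1$. So the constant in
Theorem~\ref{level} cannot be smaller than $\pi/(2\sqrt2)\approx1.11$.
\end{Example}

\begin{Remark}\label{lift}
A rectifiable path in $V/K$ has a lift to $V$ of the same length, with any
prescribed initial point in the first orbit. (Choose successive nearest
representatives along finer and finer partitions, and apply the
Arzel\`a--Ascoli theorem.) So both theorems give paths in $V$ that run
from $u$ to a point of $Kv$.
\end{Remark}

\begin{Corollary}\label{projective}
There is an absolute constant $C'$ with the following property.
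Give $\PP(V)$ the Fubini--Study metric of diameter $\pi/2$, and let
$\Psi\colon\PP(V)/K\to\Delta$ be the map onto its moment polytope.
Then any two points of $\PP(V)/K$ are joined by a path of length at most
$C'$ whose image is monotone straight. The image of the closed ball of
radius $C'\sqrt{t\log(e/t)}$ about any point $x$ contains
$(1-t)\Psi(x)+t\Delta$.
\end{Corollary}

\begin{proof}[Proof, assuming Theorem \ref{straight}]
Let $U(1)$ act by scalars, and apply the theorem to $K\times U(1)$.
Any two points of $\PP(V)/K$ are represented by unit vectors whose moments
lie in $\fa_+^*$, and these vectors are at distance at most $2$.
The moment map of $U(1)$ is $\|\cdot\|^2$, so the resulting paths and
points lie in the unit sphere.
\end{proof}

We pass from representations to manifolds by the following principle.
Its topological hypotheses are the conclusions of the Tietze--Nakajima
theorem for maps of \cite{BK}.

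\begin{Theorem}[Local Lipschitz convexity implies global Lipschitz
convexity]\label{localglobal}
Let $X$ be a compact metric space. Let $\Psi\colon X\to\R^n$ be a
continuous map that has a convex image and connected level sets and is
open as a map to its image.
Suppose that for every point there exist a neighbourhood $U$ and a constant
$L$ such that any two points of $U$ are joined by an $L$-straight path
in $X$. Then $\Psi$ is Lipschitz convex.
\end{Theorem}

\begin{Theorem}\label{manifold}
Let a compact connected Lie group $K$ act on a compact connected symplectic
manifold $M$ with moment map $\Phi$. Fix an invariant Riemannian metric,
and let $\fz^*\subset\fk^*$ be the space of central values.
Then
$$ \Phi^{-1}(\fz^*)/K\to\fz^* $$
is Lipschitz convex with respect to the distance of $M/K$.
In particular, if $K$ is a torus, then $M/K\to\fk^*$ is Lipschitz convex.
\end{Theorem}

Thus the intrinsic and ambient distances on the reduced spaces stay
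uniformly comparable as the level crosses a wall or reaches the boundary.
We prove Theorems \ref{localglobal} and \ref{manifold} in
section~\ref{sec:global}.

\section{The Kempf--Ness function along a complex line}

In this section and the next, $u$ and $v$ are distinct vectors whose moments
lie in a common chamber. After applying one element of $K$ to both vectors,
we may assume that $\lambda_0=\Phi(u)$ and $\lambda_1=\Phi(v)$ lie in
$\fa_+^*$. Let
$$ \delta=\|u-v\|,\qquad x(z)=u+z(v-u),\qquad
   \lambda_t=(1-t)\lambda_0+t\lambda_1 , $$
for $z\in\C$ and $t\in[0,1]$.

\begin{noTitle}
Let $G=K\exp(\fp)$ be the complexification of $K$. Let
$G=K\exp(\fa)N$ be its Iwasawa decomposition, where $N$ corresponds to the
\emph{negative} roots. For $\lambda\in\fa_+^*$ define
$$ b_\lambda(ke^Hn)=-2\lambda(H). $$
This function is smooth, left $K$-invariant and plurisubharmonic, and for
$g=ke^Hn$ and $\xi\in\fp$ it satisfies
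\begin{equation}\label{db}
 \frac{d}{ds}\Big|_{s=0}b_\lambda(e^{s\xi}g)=-2(k\cdot\lambda)(\xi).
\end{equation}
Indeed, if $\lambda$ is a dominant integral weight, then
$b_\lambda(g)=\log\|gy\|^2$, where $y$ is a unit lowest weight vector of
weight $-\lambda$, and the claims follow from this formula.
Every element of $\fa_+^*$ is a nonnegative combination of such weights.

Fix a faithful unitary representation $\pi$ of $K$, of dimension $m$,
extend it to $G$, and put
$$ \rho(g)=\|\pi(g)\|^2+\|\pi(g)^{-1}\|^2-2m , $$
with Hilbert--Schmidt norms. The function $\rho$ is left $K$-invariant,
strictly plurisubharmonic and nonnegative, and $\rho(1)=0$.
We use it only as a regularization, and it will not affect any constant.
\end{noTitle}

\begin{noTitle}
Fix $\eps>0$, and let
$$ E(g,z,t)=\|g\,x(z)\|^2+b_{\lambda_t}(g)+\eps\rho(g). $$
Each summand is left $K$-invariant and is plurisubharmonic in $(g,z)$.
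For $\xi\in\fp$, the value of each summand at $e^{s\xi}g$, $s\in\C$, depends
only on the real part of $s$. So each summand is convex in real $s$,
and the last one has positive second derivative if $\xi\ne0$.
Any two points of $K\backslash G$ are joined by such a curve.
Also, $\rho(e^\xi)$ grows exponentially in $\|\xi\|$, whereas
$|b_\lambda(e^\xi)|$ grows at most linearly.

Therefore $E(\cdot,z,t)$ has exactly one critical point $Kg(z,t)$ on
$K\backslash G$, and it is a nondegenerate minimum.
By the implicit function theorem it depends smoothly on $(z,t)$. Define
\begin{align*}
 F(z,t)&=\min_{g\in G}E(g,z,t),\\
 I(z,t)&=\|x(z)\|^2-F(z,t),\\
 W(z,t)&=Kg(z,t)\,x(z)\in V/K .
\end{align*}
We write $F^\eps$, $I^\eps$, $W^\eps$ when the dependence on $\eps$ matters.

Taking $g=1$ shows that $I\ge0$. Since $E$ is affine in $t$, the function
$I$ is convex in $t$. By \eqref{db}, $g=1$ is a critical point when
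$(z,t)$ is $(0,0)$ or $(1,1)$. So
\begin{equation}\label{ends}
 I(0,0)=I(1,1)=0,\qquad W(0,0)=Ku,\qquad W(1,1)=Kv .
\end{equation}
\end{noTitle}

The next proposition bounds the motion of $W$ in terms of the scalar
function $F$.

\begin{Proposition}[Speed]\label{speed}
The function $F$ is subharmonic in $z$.
Along any smooth curve $(z(s),t(s))$, the path $W(z(s),t(s))$ is locally
Lipschitz, with speed at most
$$ \sqrt{\dd F}\;|z'|+\tfrac12\sqrt{\partial_t^2I}\;|t'| . $$
\end{Proposition}

\begin{proof}
Choose $g(z,t)$ in $\exp(\fp)$, so that $w=g\,x$ is a smooth lift of $W$.
The speed of $W$ is at most the norm of the derivative of $w$ modulo
$\fk\cdot w$. So we may treat the two variables separately.

Fix $t$ and $z_0$, and let $g_0=g(z_0,t)$.
Let $\cL$ be the Levi form of $E$ on $G\times\C$ at $(g_0,z_0)$.
It is positive definite on $T_{g_0}G$. So there is $\eta\in\fg$ such that
the holomorphic curve
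$$ \Gamma(z)=(f(z),z),\qquad f(z)=e^{(z-z_0)\eta}g_0 , $$
is $\cL$-orthogonal to $T_{g_0}G$ at $z_0$.
For $\xi\in\fp$, let
$$ m_\xi(g,z,t)=\frac{d}{ds}\Big|_{s=0}E(e^{s\xi}g,z,t), $$
and let $Z_\xi$ be the holomorphic vector field that generates
$g\mapsto e^{s\xi}g$, $s\in\C$. By $K$-invariance,
$m_\xi=2\overline{Z_\xi}E$. So
$$ \partial_z(m_\xi\circ\Gamma)(z_0)=2\cL(\Gamma'(z_0),Z_\xi)=0 . $$
The function $m_\xi\circ\Gamma$ is real and vanishes at $z_0$, so it is
$O(|z-z_0|^2)$. Because the minimum is nondegenerate, the cosets $Kf(z)$
and $Kg(z,t)$ differ by $O(|z-z_0|^2)$, and
$$ F(z,t)=E(\Gamma(z),t)+O(|z-z_0|^4). $$
The first of these facts shows that the $z$-derivatives of $w$ agree,
modulo $\fk\cdot w$, with those of the holomorphic map $f(z)x(z)$.
The second, with the plurisubharmonicity of $b_{\lambda_t}$ and $\rho$,
gives
$$ \dd F(z_0,t)=\dd(E\circ\Gamma)(z_0)\ge\|(fx)'(z_0)\|^2 . $$
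This proves the claims about $z$.

Now fix $z$ and $t_0$, and let $g_0=g(z,t_0)$.
Write $Kg(z,t)=Ke^{\xi(t)}g_0$ with $\xi(t)\in\fp$ and $\xi(t_0)=0$.
Let $\xi=\xi'(t_0)$, so that $\partial_tw=\xi w$ modulo $\fk\cdot w$. Let
$$ Q=\frac{d^2}{ds^2}\Big|_{s=0}E(e^{s\xi}g_0,z,t_0)\ \ge\ 4\|\xi w\|^2 . $$
Differentiating $m_\xi(e^{\xi(t)}g_0,z,t)=0$ gives
$Q+\partial_tm_\xi=0$. Differentiating
$\partial_tF=(\partial_tE)(e^{\xi(t)}g_0)$ gives
$\partial_t^2F=\partial_tm_\xi$. So
$\partial_t^2I=Q\ge4\|\xi w\|^2$.
\end{proof}

The function $\|x(z)\|^2-\delta^2|z|^2$ is harmonic. So, for each $t$,
the function $\delta^2|z|^2-I(z,t)$ is subharmonic, and its $\dd$ is
$\dd F$. Thus Lemma~\ref{area} applies to $I(\cdot,t)$.

\begin{Lemma}[Removing the regularization]\label{limit}
There is a Borel set $Z\subset\C$ of area zero such that
$$ \lim_{\eps\to0}\Psi(W^\eps(z,t))=\lambda_t
   \qquad\text{for all } z\notin Z \text{ and } t\in[0,1]. $$
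\end{Lemma}

\begin{proof}
As $\eps$ decreases to $0$, the function $F^\eps$ decreases to
$$ F^0(z,t)=\inf_g\big(\|g\,x(z)\|^2+b_{\lambda_t}(g)\big), $$
and $I^\eps$ increases to $I^0=\|x\|^2-F^0$.
By \eqref{ends}, part (1) of Lemma~\ref{area}, and monotone convergence,
$I^0(z,0)$ and $I^0(z,1)$ are finite outside a set $Z$ of area zero.
By convexity, $I^0(z,t)$ is finite for all $z\notin Z$ and all $t$.

Fix such $z$ and $t$, and let $g_\eps$ be a minimizer. Then
$$ 0\le\eps\rho(g_\eps)\le F^\eps(z,t)-F^0(z,t)\longrightarrow0 . $$
The derivative of $\rho(e^{s\xi}g)$ at $s=0$ has absolute value at most
$2\|\pi(\xi)\|(\rho(g)+2m)$. So, by \eqref{db} and the critical point
equation, the distance from $\Phi(g_\eps x(z))$ to the orbit
$K\cdot\lambda_t$ tends to zero.
\end{proof}

\section{Proof that level sets are nearly convex and that segments have
short lifts}\label{sec:proofs}

The \emph{energy} of a path is the integral of the square of its speed.
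A path of energy $e$ has length at most $\sqrt{e\ell}$ on any parameter
interval of length $\ell$. Throughout this section, $\eps$ tends to zero
along a sequence.

\begin{proof}[Proof of Theorem \ref{level}]
Here $\lambda_0=\lambda_1$, so nothing depends on $t$, and
$I(0)=I(1)=0$. Let $c$ be the random arc of Lemma~\ref{arc}.
By Proposition~\ref{speed}, Lemmas \ref{area} and \ref{arc}, and
\eqref{ratio}, the expected energy of $W^\eps\circ c$ is at most
$$ \frac1\beta\int_\C h\,\dd F^\eps\,dA
   \le\frac\alpha\beta\,\delta^2<3.59\,\delta^2 . $$
Applying Lemma~\ref{arc} to the indicator function of $Z$, we see that,
almost surely, $c(s)\notin Z$ for almost every $s$.
By Fatou's lemma, there are one arc $c$ with this property and a
subsequence of the $\eps$'s along which the energy of $W^\eps\circ c$
is less than $1.9^2\delta^2$.

These paths run from $Ku$ to $Kv$, are equicontinuous, and have length at
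most $1.9\,\delta$. By the Arzel\`a--Ascoli theorem, a further subsequence
converges uniformly to a path $\gamma$ of length at most $1.9\,\delta$.
By Lemma~\ref{limit}, $\Psi(\gamma(s))=\lambda_0$ for almost every $s$,
and hence for all $s$.

If $\lambda$ is central, then $\Phi^{-1}(\lambda)$ is $K$-invariant.
So we may apply the result to representatives that realize the distance
between two orbits. This gives $d_\lambda\le1.9\,d$.
\end{proof}

For Theorem \ref{straight} we rescale $u$ and $v$ so that $\delta=1$.
The letter $C$ denotes absolute constants that may change from line to line.

\begin{Lemma}[Dyadic estimate]\label{dyadic}
Let $\tau=2^{-k}$, with $k\ge2$. Then
$$ \int_\tau^{2\tau}\int_{|z|\le4\tau}
   \big(\dd F+\partial_t^2I\big)\,dA\,dt\le Ck\tau^2 . $$
\end{Lemma}

\begin{proof}
We first bound $I(\cdot,1)$ near the origin.
The function $\varphi(z)=|z-1|^2-I(z,1)$ is subharmonic, is at most
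$|z-1|^2$, and vanishes at $1$.
Let $M(r)$ be its mean over the circle $|z|=r$. Then $M(4)\le17$.
On the disc $|z|\le2$ the function $9-\varphi$ is superharmonic and
nonnegative, and the Poisson kernel of this disc at the point $1$ is at
least $\frac13$. So $9\ge\frac13(9-M(2))$, that is, $M(2)\ge-18$.
Since $M$ is a convex function of $\log r$,
$$ M(r)\ge-18-35\log_2(2/r)\qquad\text{for }0<r\le2 . $$
The mean of $I(\cdot,1)$ over $|z|=r$ is $r^2+1-M(r)$. So
$$ \int_{|z|\le5\tau}I(z,1)\,dA\le Ck\tau^2 . $$
By part (1) of Lemma~\ref{area}, the integral of $I(z,0)$ over the same
disc is at most $C\tau^4$. Because $I$ is convex in $t$,
\begin{equation}\label{small}
 \int_{|z|\le5\tau}I(z,t)\,dA\le Ck\tau^3
 \qquad\text{for }0\le t\le3\tau .
\end{equation}

Let $\chi(z,t)=\chi_1(z/\tau,t/\tau)$, where $\chi_1\ge0$ is a fixed smooth
function that equals $1$ on $\{|z|\le4\}\times[1,2]$ and has compact support
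in $\{|z|<5\}\times(\frac12,3)$.
Both $\dd F=1-\dd I$ and $\partial_t^2I$ are nonnegative. So the integral
in the lemma is at most
$$ \iint\chi\,(1-\dd I+\partial_t^2I)
  =\iint\chi+\iint I\,(\partial_t^2\chi-\dd\chi). $$
The first term is at most $C\tau^3$. By \eqref{small}, the second is at
most $C\tau^{-2}\cdot\tau\cdot k\tau^3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{straight}]
Choose $\zeta$ uniformly at random in the disc $|\zeta-\frac12|\le\frac12$.
Consider the broken line
$$ z(t)=\begin{cases}2t\zeta,&0\le t\le\frac12,\\
          1+2(1-t)(\zeta-1),&\frac12\le t\le1,\end{cases} $$
and the path $\gamma^\eps(t)=W^\eps(z(t),t)$ from $Ku$ to $Kv$.
For $k\ge2$ and $\tau=2^{-k}$, let $e_k$ be the energy of $\gamma^\eps$ on
$$ J_k=[\tau,2\tau]\cup[1-2\tau,1-\tau]. $$
For $t\in[\tau,2\tau]$ we have $|z'(t)|\le2$, and the random point $z(t)$
lies in the disc $|z|\le4\tau$ and has density at most $1/(\pi\tau^2)$.
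By Proposition~\ref{speed} and Lemma~\ref{dyadic}, the expected energy on
$[\tau,2\tau]$ is at most $Ck$. Exchanging $u$ and $v$ replaces $(z,t)$ by
$(1-z,1-t)$ and gives the same bound on the other half of $J_k$.
So $\EE\,e_k\le Ck$.

Fix an integer $j\ge2$. Then
$$ \EE\sum_{k\ge2}2^{-|k-j|/2}\,\frac{e_k}{k}\le C . $$
By Fubini's theorem, almost surely $z(t)\notin Z$ for almost every $t$.
By Fatou's lemma, there are one $\zeta$ with this property and a
subsequence of the $\eps$'s along which the sum above is at most $C+1$.
Along this subsequence $e_k\le Ck\,2^{|k-j|/2}$, and so
\begin{equation}\label{pieces}
 \text{length of }\gamma^\eps\text{ on }J_k
 \ \le\ C\sqrt k\;2^{-k/2+|k-j|/4}.
\end{equation}
The energy bounds give equicontinuity on each $J_k$, and the summability
of \eqref{pieces} gives equicontinuity at $t=0$ and $t=1$.
So a further subsequence converges uniformly to a path $\gamma$ from $Ku$
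to $Kv$ that also satisfies \eqref{pieces}.
By Lemma~\ref{limit} and continuity, $\Psi(\gamma(t))=\lambda_t$ for
all~$t$.

Taking $j=2$ and summing \eqref{pieces} over $k$ proves (a).
It also proves (b) for $t>\frac12$.
For $t\le\frac12$, choose $j$ with $2^{-j}<t\le2^{1-j}$.
Summing \eqref{pieces} over $k\ge j$ gives
$$ d(Ku,\gamma(t))\le C\sqrt j\;2^{-j/2}\le C\sqrt{t\log(e/t)} . $$
\end{proof}

\section{Proof that local Lipschitz convexity implies global Lipschitz
convexity}\label{sec:global}

\begin{proof}[Proof of Theorem \ref{localglobal}]
By compactness, there exist $r>0$ and $L$ such that any two points at
distance less than $r$ are joined by an $L$-straight path.
Call a finite sequence of points a \emph{chain} if consecutive points are at
distance less than $r$.

There exists $\eta>0$ such that
\begin{equation}\label{uniformopen}
 \Psi(B(x,r))\supset\Psi(X)\cap B(\Psi(x),\eta)
 \qquad\text{for all }x\in X .
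\end{equation}
Otherwise there would be points $x_i\to x$ and values
$\lambda_i\to\Psi(x)$ in $\Psi(X)$ with $\lambda_i\notin\Psi(B(x_i,r))$.
But openness gives $\lambda_i\in\Psi(B(x,r/2))$ for large $i$,
which is a contradiction.

Let $x$ and $y$ be points with $d(x,y)\ge r$. Divide the segment
$[\Psi(x),\Psi(y)]$, which lies in $\Psi(X)$, into $N_1$ equal parts of
length less than $\eta$, where $N_1$ depends only on $\eta$ and the
diameter of $\Psi(X)$. By \eqref{uniformopen}, the division points lift to a
chain from $x$ to a point $x'$ in the level set of $y$.

This level set is connected, so it contains a chain from $x'$ to $y$.
In such a chain with the fewest points, points that are not consecutive are
at distance at least $r$. Since $X$ is compact, the number of steps is
bounded by a number $N_2$ that depends only on $X$ and $r$.

Join consecutive points of the two chains by $L$-straight paths.
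The image of the concatenation is monotone straight, and the length of the
concatenation is at most $(N_1+N_2)Lr\le(N_1+N_2)L\,d(x,y)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{manifold}]
The map from $M/K$ to the Weyl chamber has a convex image and connected
level sets, and it is open as a map to its image \cite{Ki,Sj,Kn}.
These properties pass to its restriction to the preimage of $\fz^*$,
which is the compact space $X=\Phi^{-1}(\fz^*)/K$.
It remains to check the local hypothesis of Theorem~\ref{localglobal}.

Let $p\in M$ be a point such that $\lambda=\Phi(p)$ is central, and let $H$
be its stabilizer. Fix an $H$-invariant splitting
$\fk^*=\fh^*\oplus\fh^0$, where $\fh^0$ is the annihilator of $\fh$.
By the local normal form theorem \cite{GS2}, a neighbourhood of $Kp$ is
isomorphic to a neighbourhood of the zero section in
$$ K\times_H(\fh^0\times S),\qquad
   \Phi[k,\nu,w]=\lambda+k\cdot(\nu+\Phi_S(w)), $$
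where $S$ is a unitary representation of $H$ with quadratic moment map
$\Phi_S$. Near $Kp$, the distance of $M/K$ is bi-Lipschitz equivalent to
the distance of $(\fh^0\times S)/H$.

Take two points of $X$ near $Kp$, with representatives $(\nu_0,w_0)$ and
$(\nu_1,w_1)$ that realize the latter distance.
The values $\nu_i+\Phi_S(w_i)$ are central, so each $\nu_i$ and each
$\Phi_S(w_i)$ is fixed by $H$. Apply part (a) of Theorem~\ref{straight} to
the identity component of $H$, and lift the path by Remark~\ref{lift}.
We obtain a path $w(t)$ from $w_0$ to a point of $Hw_1$, of length at most
$C\|w_0-w_1\|$, with
$$ \Phi_S(w(t))=(1-t)\Phi_S(w_0)+t\Phi_S(w_1). $$
The path $((1-t)\nu_0+t\nu_1,\,w(t))$ ends in the $H$-orbit of
$(\nu_1,w_1)$, and $\Phi$ is affine and central along it.
Its length is at most $C+1$ times the distance between the two
representatives. In particular, it stays in the model neighbourhood if the
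two points are close enough to $Kp$.
\end{proof}

\section{Examples}\label{sec:examples}

\begin{noTitle}
Let $U(d)\times U(1)^n$ act on complex $d\times n$ matrices $X$.
The moment map records $XX^*$ and the squared norms of the columns.
The \emph{unit norm tight frames}, that is, the matrices with unit columns
and $XX^*=\frac nd\,\mathrm{Id}$, form a central level set.
By Theorem~\ref{level}, any such frame $X$ can be deformed through unit
norm tight frames into any other such frame $Y$, up to a unitary
transformation and phases of the columns, along a path of length at most
$1.9\,\|X-Y\|$. Lengths here are in the Hilbert--Schmidt norm.
\end{noTitle}

\begin{noTitle}
Let $U(n_1)\times\dots\times U(n_r)$ act on
$\C^{n_1}\otimes\dots\otimes\C^{n_r}$. The moment of a unit vector is the
list of its one-body reduced density matrices.
Let $u$ and $v$ be pure states with the same reduced density matrices.
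Then $u$ can be deformed into $v$, up to local unitary transformations,
along a path of length at most $1.9\,\|u-v\|$ on which all the marginal
spectra are constant.
By Corollary~\ref{projective}, any two pure states are joined, up to local
unitary transformations, by a path of bounded length on which the marginal
spectra vary linearly. The bounds depend neither on the number of parties
nor on their dimensions.
\end{noTitle}

We now turn to gauge theory.

\begin{noTitle}\label{gauge}
Fix a Hermitian vector bundle over a closed Riemann surface with an area
form. Its unitary connections form a complex affine space $\cA$, with the
$L^2$ metric. The unitary gauge group $\cG$ acts isometrically, and the
complex gauge group $\cG^\C$ acts by complex affine maps.
The moment map $\Phi$ is a multiple of the difference between the curvature
and a central constant \cite{AB}. We normalize it so that
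$$ d\Phi_A(a)(\xi)=2\operatorname{Re}\langle\xi\cdot A,a\rangle $$
for Hermitian endomorphisms $\xi$, where $\xi\cdot A$ denotes the
infinitesimal action. Let $\cM$ be the space of irreducible connections in
$\Phi^{-1}(0)$ modulo $\cG$, with the quotient Riemannian metric.
In degree zero, $\Phi^{-1}(0)$ consists of the flat connections.

We use the following standard facts \cite{NS,D1,D2}.
\begin{enumerate}
\item[(i)] There is a function $D(g,A)$ on $\cG^\C\times\cA$, left
$\cG$-invariant in $g$, with $D(1,A)=0$,
$$ \frac{d}{ds}\Big|_{s=0}D(e^{s\xi}g,A)=2\Phi(gA)(\xi), $$
and $D(g'g,A)=D(g',gA)+D(g,A)$.
\item[(ii)] The holomorphic structure defined by $A$ is stable if and only
if $gA$ is irreducible and $\Phi(gA)=0$ for some $g$.
Such a $g$ minimizes $D(\cdot,A)$. It is unique up to $\cG$ and scalars,
and it can be chosen to depend smoothly on $A$ locally.
\item[(iii)] In a holomorphic family of bundles, the members that are not
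stable form a closed analytic subset of the base.
\end{enumerate}
\end{noTitle}

\begin{Theorem}\label{bundles}
Let $A_0$ and $A_1$ be irreducible connections in $\Phi^{-1}(0)$. Then
$$ \operatorname{dist}_\cM([A_0],[A_1])
   \le1.9\,\inf_{k\in\cG}\|A_0-kA_1\|_{L^2} . $$
\end{Theorem}

\begin{proof}
It suffices to prove the bound $1.9\,\delta$, where $\delta=\|A_0-A_1\|$.
Let $A(z)=A_0+z(A_1-A_0)$. By (iii), $A(z)$ is stable outside a discrete
set $Z$, which contains neither $0$ nor $1$.
By (ii) we get a smooth map $W\colon\C\smallsetminus Z\to\cM$. Let
$$ J(A)=-\inf_gD(g,A)\ge0,\qquad I(z)=J(A(z)). $$
Then $I$ is smooth outside $Z$, and $I(0)=I(1)=0$.

Fix $z_0\notin Z$ and a minimizer $g$ for $A(z_0)$.
Write $gA(z)=B+(z-z_0)b$, so that $\Phi(B)=0$. By (i),
\begin{equation}\label{cocycle}
 I(z)=J(B+(z-z_0)b)-D(g,A(z)).
\end{equation}
We compute $\dd$ of both terms. First,
\begin{equation}\label{ddD}
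 \dd\,D(g,A(z))=\|b\|^2-\delta^2 .
\end{equation}
Indeed, this holds for every $g\in\cG^\C$, with $b=(gA)'$. Both sides are
left $\cG$-invariant and vanish at $g=1$. Along $e^{s\xi}g$, both have
derivative $2\langle L_\xi b,b\rangle$, where $L_\xi$ is the linear part of
the affine map $A\mapsto\xi\cdot A$.

Next, up to terms of third order in $(\xi,a)$,
$$ D(e^\xi,B+a)=4\operatorname{Re}\langle\xi\cdot B,a\rangle
   +2\|\xi\cdot B\|^2 . $$
So the second order part of $J(B+a)$ is $2\|Pa\|^2$, where $P$ is the
orthogonal projection to the real subspace $\{\xi\cdot B\}$.
Since $\Phi(B)=0$, this subspace is orthogonal to its multiple by $i$, and
the sum of the two is the tangent space of $\cG^\C B$.
Write $b=b'+b''$, with $b'$ in this tangent space and $b''$ orthogonal to it.
Then $\dd$ of the first term in \eqref{cocycle} at $z_0$ is
$\|Pb\|^2+\|P(ib)\|^2=\|b'\|^2$. With \eqref{ddD}, this gives
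$$ \dd(\delta^2|z|^2-I)(z_0)=\|b''\|^2 . $$
The number $\sigma(z_0)=\|b''\|$ is the norm of the derivative of $W$
at $z_0$.

Thus $\delta^2|z|^2-I$ is subharmonic outside $Z$. It is bounded above by
$\delta^2|z|^2$, so it extends subharmonically across $Z$, with the same
bound. By Lemma~\ref{area}, $\int h\sigma^2\,dA\le\alpha\delta^2$.
The random arc $c$ of Lemma~\ref{arc} almost surely misses $Z$, and by
\eqref{ratio} the expected energy of $W\circ c$ is less than
$1.9^2\delta^2$. So one of these paths has length at most $1.9\,\delta$.
\end{proof}

\section{Earlier results}\label{sec:earlier}

We know of no earlier bound, uniform in the group and the representation,
that compares the intrinsic distance of a symplectic quotient with the
distance between orbits. The closest results are the following.

\begin{Remark}\ 
\begin{itemize}
\item
Convexity, connectedness and openness, without estimates, are proved in
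\cite{A,GS,Ki,Sj,Kn,BK}. The formulation by paths is taken from \cite{BK}.
Our proofs of Theorems \ref{level} and \ref{straight} do not use these
results. The proof of Theorem~\ref{manifold} does.

\item
Connectedness of spaces of unit norm tight frames was a conjecture
until it was proved by Cahill, Mixon and Strawn \cite{CMS}.
Needham and Shonkwiler \cite{NSh} deduced the complex case from the
connectedness of level sets of moment maps.
Theorem~\ref{level} adds a bound on length that is optimal within a
factor of two.

\item
K\"ahler reduction does not decrease holomorphic sectional curvature.
So Tsukamoto's theorem \cite{Ts} bounds the diameter of a \emph{smooth}
symplectic quotient of $\PP(V)$. It does not compare distances between
nearby orbits.

\item
A set whose intrinsic and ambient distances are comparable is called
Lipschitz normally embedded. Kerner, Pedersen and Ruas \cite{KPR} prove this
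property for several spaces of matrices. They also give a local to global
statement for a single compact set. Theorem~\ref{localglobal} is an analogue
for all the levels of a map at once.

\item
Part (b) of Theorem~\ref{straight} is related to the Paulsen problem, which
asks for the distance from an approximate equal norm tight frame to an exact
one. The idea of perturbing a point and then moving it by the complexified
group is due, in that setting, to Kwok, Lau, Lee and Ramachandran
\cite{KLLR}; see also \cite{HM,Pa}. We claim no new bound for that problem.

\item
The function $E$ is a regularized Kempf--Ness function \cite{KN}.
The use of extremal weight vectors to prove convexity goes back to Mumford
\cite{Ne}; see also \cite{GSj}.
That the minimum $F$ is subharmonic is a case of the minimum principle of
Kiselman and Loeb \cite{Kis,Lo}.

\item
Lemma~\ref{arc} is a weighted form of the length--area method \cite{Ah}.
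Y.~Li \cite{Li} bounds K\"ahler distances in terms of the modulus of
continuity of a potential; see also \cite{GGZ}.
We have no such modulus. We use instead that the potential lies below a
quadratic function and touches it at the two endpoints.
\end{itemize}
\end{Remark}

\begin{Remark}
We do not know the best constant in Theorem~\ref{level}, nor whether the
logarithm in Theorem~\ref{straight} is needed.
At values that are not central, our bounds are in terms of representatives
whose moments lie in a common chamber. We do not know whether the distance
between such representatives can be replaced by the distance between the
orbits. The constant in Theorem~\ref{manifold} depends on the manifold,
the action and the metric.
\end{Remark}

\end{document}
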